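\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,xspace,fullpage,boxedminipage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\qpr}{\textsf{QP-Ratio}\xspace}
\newcommand{\nqpr}{\textsf{Normalized QP-Ratio}\xspace}
\newcommand{\gr}{\textsf{Gap-Rank}\xspace}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\exc}{\mathsf{exc}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
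\DeclareMathOperator{\sign}{sign}

\title{Polynomial Hardness of Quadratic Programming\\ with a Ratio Objective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximizing a quadratic form over $\{-1,1\}$ values admits a logarithmic approximation. Far less is understood once a variable may also be $0$ and the form is divided by the size of the support. Bhaskara, Charikar, Manokaran and Vijayaraghavan introduced two problems of this kind,
\[
\qpr:\ \max_{\{-1,0,1\}^N}\frac{\sum_{i\ne j}a_{ij}x_ix_j}{\sum_i x_i^2},
\qquad
\nqpr:\ \max_{\{-1,0,1\}^N}\frac{\sum_{i\ne j}a_{ij}x_ix_j}{\sum_i d_ix_i^2},
\]
where $d_i=\sum_j|a_{ij}|$. They gave an $\tilde O(N^{1/3})$ approximation for the first, excluded constant factors under an average-case hypothesis, and asked for a proof of $N^\eps$ hardness.

We give such a proof from the Exponential Time Hypothesis. For some $\eps>0$, neither problem has a polynomial time $N^\eps$ approximation unless 3SAT with $n$ clauses can be solved in time $2^{O(n^{0.51})}$. The reduction is deterministic. It applies to \qpr with entries in $\{-1,0,1\}$, and to Trevisan's GainRatio.

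The main ingredient is an analogue of the PCP theorem for the rank metric. We encode a formula by a constant number of equations in matrices of order about $\sqrt n$. If the formula is unsatisfiable, some equation always fails by a matrix of linear rank. The polynomial Freiman--Ruzsa theorem turns this gap in rank into a polynomial gap in the ratio.
\end{abstract}

\section{Introduction}

For quadratic objectives over $\{\pm1\}$, algorithms and lower bounds are within sight of each other. Semidefinite programming gives an $O(\log N)$ approximation \cite{NRT,CW}, and a power of $\log N$ is hard \cite{ABHKS}. The picture changes when a solution may switch variables off and is charged for those it keeps.

This paper concerns the two basic problems of that kind, introduced by Bhaskara, Charikar, Manokaran and Vijayaraghavan \cite{BCMV}. The input is a symmetric $N\times N$ matrix $A$ with zero diagonal, and the maximum is over nonzero $x\in\{-1,0,1\}^N$:
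\[
\qpr:\ \max_x\frac{x^TAx}{\sum_i x_i^2},
\qquad
\nqpr:\ \max_x\frac{x^TAx}{\sum_i d_ix_i^2},\quad d_i=\sum_j|a_{ij}|.
\]
Both arise elsewhere. With entries in $\{-1,0,1\}$, \qpr is the problem of finding two polarized communities in a signed network \cite{Bonchi}. With nonpositive entries, \nqpr is the \emph{GainRatio} from Trevisan's spectral algorithm for Max Cut \cite{Trevisan}.

Bhaskara et al.\ approximate \qpr within $\tilde O(N^{1/3})$. They show that it is APX-hard, and they exclude every constant factor assuming that random $k$-AND is hard. They conjecture that the truth is a fixed power of $N$, and pose the development of machinery for proving this as a challenge.

Worst-case lower bounds for neighboring problems stop just short of a fixed power. Manurangsi \cite{Manurangsi} proved $N^{1/\mathrm{poly}\log\log N}$ hardness for Densest $k$-Subgraph under the Exponential Time Hypothesis (ETH). Under Gap-ETH, Dinur \cite{Dinur} showed that approximating Label Cover within $N^\alpha$ takes time $N^{\Omega(\exp(1/\alpha))}$, which for fixed $\alpha$ is a fixed polynomial. Closest to our work, Bhattiprolu \cite{Bhattiprolu} recently proved $2^{\log^{1-\eps}N}$ hardness for the $\ell_2/\ell_1$ distortion of a subspace, and hence for maximizing a quadratic form over the $\ell_1$ ball. His assumption is that NP has no randomized quasi-polynomial algorithms.

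\subsection{Our results}

We prove the conjecture of \cite{BCMV} under ETH. In Section~\ref{sec:hard} we show that \qpr is hard to approximate within $N^\eps$ for an absolute constant $\eps>0$, even when all entries lie in $\{-1,0,1\}$. It is enough to assume that 3SAT with $n$ clauses has no $2^{O(n^{1/2+\delta})}$ time algorithm for some $\delta>0$. Under ETH itself, for every $c<1$ some polynomial factor stays hard in time $N^{O((\log N)^c)}$. Section~\ref{sec:nqpr} gives the same bounds for GainRatio, and so for \nqpr.

The reduction passes through a problem about subspaces: find a linear map over $\F_2$ whose graph has a small image under each of several given projections. The size of an image is not a convex quantity. We replace it by a sum of Fourier $\ell_1$ norms, which is convex and is exact on subspaces. To decode a subspace from a good solution we use the Balog--Szemer\'edi--Gowers theorem and the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}. Decoding of this kind goes back to Samorodnitsky \cite{Samorodnitsky} and to Green and Sanders \cite{GS}.

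The resulting instance has size exponential in the length of a \emph{vector}, while a \emph{matrix} holds quadratically more information. This is where we gain. The difficulty is that decoding recovers the matrix only up to an error of small linear rank. Section~\ref{sec:rank} therefore constructs matrix equations whose unsatisfiability survives such errors. We write the formula as equations over a division algebra, pass to matrix representations, and remove the errors with a noncommutative error locator. The locator is modeled on the bivariate test of Polishchuk and Spielman \cite{PS}. Division algebras are a classical source of codes with large rank distance \cite{Gabidulin,SRS}. Gaps for rank problems are also known (see \cite{GRT} and its references), but we need a linear gap with matrices much smaller than the formula. The PCP theorem is not used.

Two limits should be stated. Our $\eps$ is very small, and we do not determine the right exponent. Also, our instances can be decided in time $N^{O(\log N)}$, so the method does not give hardness under $\mathbf P\ne\mathbf{NP}$ alone.

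\section{Hardness of Approximating QP-Ratio}\label{sec:hard}

Write $\opt(A)$ for the \qpr value of $A$. Logarithms are to base two. Throughout, $n$ is the number of clauses of a 3SAT formula, and is larger than a suitable constant. The goal of this section is the following theorem.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are $\eps>0$ and a deterministic reduction, running in time $2^{O(n^{1/2+\delta})}$, that maps a 3SAT formula to a number $\tau>0$ and an $N\times N$ instance $A$ of \qpr with entries in $\{-1,0,1\}$, such that:
\begin{itemize}
\item if the formula is satisfiable, then $\opt(A)\ge\tau$;
\item if it is not, then $\opt(A)\le\tau/N^{\eps}$.
\end{itemize}
\end{theorem}

An $N^{\eps/2}$ approximation in time $N^{O((\log N)^c)}$ would thus decide 3SAT in time $2^{O(n^{(1/2+\delta)(1+c)})}$. ETH forbids time $2^{o(n)}$ \cite{IPZ}, so it is violated when $c<1$ and $\delta$ is small. Taking $c=0$ and $\delta=0.01$ gives the statement in the abstract.

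\subsection{An intermediate problem}

\begin{definition}[\gr]
An instance consists of a splitting $\F_2^M=U\times V$ with $\dim U=D$, linear maps $\pi_1,\dots,\pi_J$ defined on $\F_2^M$, and integers $0\le e_j\le D$. A linear map $F:U\to V$ has graph $\Gamma_F=\{(u,Fu):u\in U\}$ and \emph{excess}
\[
\exc(F)=\max_j\big(\dim\pi_j(\Gamma_F)-e_j\big).
\]
For a constant $\gamma>0$, the problem is to tell apart the following cases.
\begin{itemize}
\item \textbf{YES:} Some $F$ has $\exc(F)\le0$.
\item \textbf{NO:} Every $F$ has $\exc(F)>\gamma D$.
\end{itemize}
\end{definition}

The next theorem is proved in Section~\ref{sec:rank}.

\begin{theorem}\label{thm:gaprank}
For every $\delta>0$ there are $\gamma>0$ and a deterministic reduction from 3SAT to \gr, running in time $2^{O(n^{1/2+\delta})}$, whose output satisfies $n^{1/2}\le D=O(n^{1/2+\delta})$, $M=O(D)$ and $J\le D$.
\end{theorem}

\subsection{Reduction from \gr}

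We first need a norm that measures the size of a projection. Let $\pi$ be a linear map on $\F_2^M$ with kernel $S$, and pick a point $x_C$ in each coset $C$ of $S$. For $f:\F_2^M\to\mathbb R$ put
\[
\norm f_\pi=\sum_{C}\ \sum_{\chi}\Big|\E_{s\in S}f(x_C+s)\chi(s)\Big|,
\]
where $\chi$ runs over the characters of $S$. This is the $\ell_1$ norm of $2^M$ linear forms in $f$, each bounded by $\norm f_\infty$. When $\pi$ is the identity it is $\norm f_1=\sum_x|f(x)|$. When $\pi=0$ it is $\norm{\hat f}_1$, where $\hat f(\chi)=\E_xf(x)\chi(x)$. All $\ell_p$ norms are taken with counting measure.

\begin{claim}\label{cl:norm}
(a) For a subspace $\Gamma$, we have $\norm{1_\Gamma}_\pi=|\pi(\Gamma)|$. (b) If $|f|\ge\beta>0$ on a set $H$, then $|\pi(H)|\le\norm f_\pi/\beta$.
\end{claim}
\begin{proof}
On each coset that meets $\Gamma$, the function $1_\Gamma$ is the indicator of an affine subspace. The absolute values of its Fourier coefficients sum to $1$, which gives (a). By Fourier inversion, the inner sum for a coset $C$ is at least $\max_C|f|$. This gives (b).
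\end{proof}

\begin{center}
\begin{boxedminipage}{0.96\linewidth}
\smallskip
\noindent\textbf{Input}: An instance of \gr.\\
\textbf{Output}: A ratio $\vartheta(\phi)$, to be maximized over nonzero $\phi:U\times V\to[-1,1]$.

\smallskip
\noindent\textbf{Construction}:
\begin{itemize}
\item Add the constraints $(\pi,e)=(0,0)$ and $(\pi,e)=(\mathrm{id},D)$, which every $F$ satisfies. From now on $J$ counts these too.
\item Define the linear forms $f(u,a)=\E_{v\in V}\phi(u,v)(-1)^{\langle a,v\rangle}$ for $(u,a)\in U\times V$.
\item Set
\[
\nu(f)=\frac1J\sum_{j=1}^J2^{-e_j}\norm f_{\pi_j},
\qquad
\vartheta(\phi)=\frac{\E_{u,v}\phi(u,v)^2}{\nu(f)}.
\]
\end{itemize}
\end{boxedminipage}
\end{center}

\begin{lemma}[Completeness]\label{lem:comp}
If $\exc(F)\le0$ for some $F$, then there is a $\pm1$ valued $\phi$ with $\nu(f)\le1$.
\end{lemma}
\begin{proof}
Take $\phi(u,v)=(-1)^{\langle Fu,v\rangle}$. Then $f=1_{\Gamma_F}$, and Claim~\ref{cl:norm}(a) applies.
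\end{proof}

For soundness we quote two results. Let $\cE(H)$ count the solutions of $x_1+x_2=x_3+x_4$ in a set $H\subseteq\F_2^M$, and let $K\ge1$.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers; see \cite[Theorem 1.1]{RS}.) If $\cE(H)\ge|H|^3/K$, then some $H_1\subseteq H$ has $|H_1|=\Omega(|H|/K)$ and $|H_1+H_1|=O(K^4|H_1|)$.
\item (Polynomial Freiman--Ruzsa \cite[Theorem 1.2]{GGMT}.) If $|H_1+H_1|\le K|H_1|$, then $H_1$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|H_1|$.
\end{itemize}

\begin{lemma}[Soundness]\label{lem:sound}
If $\vartheta(\phi)\ge\eta$ with $0<\eta\le1$, then some $F$ has $\exc(F)\le C_0\log(J/\eta)$, where $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
Let $K=J/\eta\ge2$ and $\nu=\nu(f)$. By Parseval's identity,
\begin{equation}\label{eq:rows}
\sum_af(u,a)^2=\E_v\phi(u,v)^2\le1\qquad\text{for every }u.
\end{equation}
Hence $\eta\nu2^D\le\norm f_2^2\le2^D$. In particular $\nu\le1/\eta$, so
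\begin{equation}\label{eq:proj}
\norm f_{\pi_j}\le K2^{e_j}\qquad\text{for every }j.
\end{equation}
This includes $\norm{\hat f}_1\le K$ and $\norm f_1\le K2^D$. We also have
\[
\eta\nu2^D\le\norm f_2^2\le\norm f_\infty\norm f_1\le\norm{\hat f}_1\norm f_1\le J^2\nu^22^D.
\]
So $\nu\ge\eta/J^2$, and $\norm f_2^2\ge2^D/K^2$.

Call a point \emph{heavy} if $|f|\ge\beta:=1/(2K^3)$ there. The other points contribute at most $\beta\norm f_1\le2^D/(2K^2)$ to $\norm f_2^2$. By \eqref{eq:rows}, at least $2^D/(2K^2)$ values of $u$ therefore have a heavy point $(u,a)$. Form a set $H$ by choosing one heavy point for each such $u$.

We show next that $H$ has many additive quadruples. Let $g=\sign(f)1_H$ and $\tilde g(\chi)=\sum_xg(x)\chi(x)$. H\"older's inequality gives
\[
\beta|H|\le\sum_xf(x)g(x)=\sum_\chi\hat f(\chi)\tilde g(\chi)
\le\norm{\hat f}_1^{1/2}\,\norm{\hat f}_2^{1/2}\,\norm{\tilde g}_4 .
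\]
Here $\norm{\hat f}_2^2\le2^{D-M}$ and $\norm{\tilde g}_4^4\le2^M\cE(H)$. Taking fourth powers,
\[
\cE(H)\ge\frac{\beta^4|H|^4}{K^22^D}\ge\frac{|H|^3}{32K^{16}}.
\]
The two quoted theorems now give a subspace $\Gamma$ with $|\Gamma|\le2^D$, and a set $H'\subseteq H$ inside one coset of $\Gamma$, such that $|H'|\ge2^{D-\ell}$ with $\ell=O(\log K)$.

The points of $H'$ have distinct $U$-coordinates. So the projection of $\Gamma$ to $U$ has dimension at least $D-\ell$. Choose a linear $F:U\to V$ with $(u,Fu)\in\Gamma$ for all $u$ in this projection. Then $\dim\pi_j(\Gamma_F)\le\dim\pi_j(\Gamma)+\ell$ for every $j$. Finally, $H'$ fills at least a $2^{-\ell}$ fraction of its coset, and the fibers of $\pi_j$ on that coset have equal size. By Claim~\ref{cl:norm}(b) and \eqref{eq:proj},
\[
|\pi_j(\Gamma)|\le2^\ell|\pi_j(H')|\le2^\ell\cdot2K^4\cdot2^{e_j}.
\]
Thus $\exc(F)\le2\ell+\log(2K^4)$.
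\end{proof}

\subsection{From the ratio $\vartheta$ to QP-Ratio}

For any symmetric matrix $Q$, define
\[
\val(Q)=\sup\big\{z^TQz/\norm z_1\ :\ z\ne0,\ \norm z_\infty\le1\big\}.
\]
Scaling $z$ down shows that $\val(Q)\ge0$. If $A$ has zero diagonal, then $\val(A)=\opt(A)$. Indeed, set $x_i=\sign(z_i)$ with probability $|z_i|$ and $x_i=0$ otherwise, independently. Then
\[
z^TAz=\E x^TAx\le\opt(A)\E\norm x_1=\opt(A)\norm z_1.
\]

Weights and diagonal entries can be removed by a blow-up. The next lemma extends a device from \cite{BCMV}, and is proved in Appendix~\ref{app:unweighted}.

\begin{lemma}\label{lem:blowup}
Let $Q$ be a symmetric integer matrix of order $N_0$, let $\norm Q_1=\sum_{i,j}|Q_{ij}|$, and let $P\ge\norm Q_1$ be a power of two. In time polynomial in $N_0$ and $P$ one can construct an instance $A$ of \qpr of order $N_0P^2$, with entries in $\{-1,0,1\}$, such that
\[
|\opt(A)-P\,\val(Q)|\le1+\sqrt P\,\norm Q_1.
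\]
\end{lemma}

It remains to express the denominator $\nu$. We do this with extra variables and a quadratic penalty, a standard step that also appears in \cite{Bhattiprolu}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:gaprank} and the construction above. Let $\eta=2^{-\lfloor\gamma D/(2C_0)\rfloor}$. Since $J\le D+2$, we have $C_0\log(J/\eta)\le\gamma D$. By Lemma~\ref{lem:sound}, in the NO case $\vartheta(\phi)<\eta$ for every $\phi$.

The quantity $\nu(f)$ is the $\ell_1$ norm of $J2^M$ linear forms in $\phi$, each bounded by $\norm\phi_\infty$. Repeat each form $2^M$ times to obtain a matrix $B$ with $h=J4^M$ rows. Then $\norm{B\phi}_1=2^M\nu(f)$, and so $\vartheta(\phi)=\norm\phi_2^2/\norm{B\phi}_1$. On variables $z=(\phi,y)$, with $y\in[-1,1]^h$, define $Q$ by
\[
z^TQz=\norm\phi_2^2-h\norm{y-B\phi}_2^2.
\]

In the YES case take $\phi$ from Lemma~\ref{lem:comp} and $y=B\phi$. Then $z^TQz=2^M$ and $\norm z_1\le2\cdot2^M$, so $\val(Q)\ge1/2$.

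In the NO case consider any $z$ with $z^TQz>0$. Then
\[
\norm{y-B\phi}_1\le\sqrt h\,\norm{y-B\phi}_2<\norm\phi_2\le\norm\phi_1.
\]
Hence $\norm{B\phi}_1\le\norm z_1$, and $z^TQz\le\norm\phi_2^2\le\eta\norm{B\phi}_1\le\eta\norm z_1$. So $\val(Q)\le\eta$.

The order of $Q$ and the magnitude of its entries are $2^{O(M)}$, and the entries have a common denominator $\Delta=2^{O(M)}$. Apply Lemma~\ref{lem:blowup} to $\Delta Q$, with $P=2^{O(M)}$ large enough that the error is at most $P\Delta\eta$. The result has $N=2^{O(D)}$ variables. Its value is at least $\tau=P\Delta(1/2-\eta)$ in the YES case, and at most $2P\Delta\eta$ in the NO case. The ratio of these is $2^{\Omega(D)}=N^{\Omega(1)}$.
\end{proof}

\section{Hardness of \gr}\label{sec:rank}

We obtain \gr from a gap version of solving matrix equations.

\begin{definition}
A \emph{system} over a ring is a list of equations in unknowns $w_1,w_2,\dots$, each of the form
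\[
w_i+w_j=w_l,\qquad w_iw_j=w_l,\qquad\text{or}\qquad w_i=\kappa,
\]
where $\kappa$ is a given element of the ring. The \emph{defect} of an equation under an assignment is the difference of its two sides.
\end{definition}

All our rings have characteristic two. So $O(1)$ polynomial equations of bounded length can be rewritten as a system of $O(1)$ equations, by naming every subexpression. Over matrices, if all defects of the new system have rank at most $\ell$, then those of the original equations have rank $O(\ell)$. This holds because rank is subadditive and $\rank(AB-A'B')\le\rank(A-A')+\rank(B-B')$.

\begin{theorem}\label{thm:matrix}
For every $\delta>0$ there are constants $c,\gamma'>0$ and a deterministic reduction with the following properties. Given a 3SAT formula, it runs in time $2^{O(L)}$, where $n^{1/2}\le L=O(n^{1/2+\delta})$. It outputs a power of two $q\le L$ and a system of at most $c$ equations over the $L\times L$ matrices over $\F_q$, such that:
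\begin{itemize}
\item if the formula is satisfiable, then the system has a solution;
\item if it is not, then under every assignment some defect has rank greater than $\gamma'L$.
\end{itemize}
\end{theorem}

A single violated clause must produce a defect of large rank. Matrix rings are badly suited to this, since they have nonzero elements of rank one. We therefore encode the formula over a division ring first, and move to matrices afterwards.

\subsection{A division algebra}

Fix $d\ge3$ with $(d+1)/(2d-2)<1/2+\delta$. Implicit constants in this section may depend on $d$. For an integer $b$ chosen below, set
\[
r=2^b-1,\qquad q=4^b,\qquad L=r^{d+1},
\]
and let $\omega\in\F_q$ have multiplicative order $r$. Note that $r=L=1$ in $\F_q$.

Let $\cA$ be the $\F_q$-algebra with invertible generators $X_0,Z_0,\dots,X_d,Z_d$, subject to
\[
Z_iX_i=\omega X_iZ_i,
\]
with all other pairs of generators commuting. This is a quantum torus. The monomials $\prod_iX_i^{\alpha_i}Z_i^{\beta_i}$ with integer exponents form a basis, and a product of two monomials is a nonzero multiple of a monomial. Comparing lexicographically leading terms shows that $\cA$ has no zero divisors.

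The $r$-th power of each generator is central. Call a monomial \emph{reduced} if its exponents lie in $\{0,\dots,r-1\}$. There are $L^2$ reduced monomials. Every element of $\cA$ is a unique combination of them, with coefficients that are Laurent polynomials in the $2d+2$ central variables $X_i^r,Z_i^r$. We say that it has \emph{degree at most $h$} if all exponents in these Laurent polynomials lie in $[-h,h]$. Elements of degree at most $h$ and $h'$ have a product of degree at most $h+h'+1$.

Now allow the coefficients to lie in the field $\K$ of rational functions in the central variables, and call the resulting ring $\cD$. It has finite dimension over $\K$ and no zero divisors. So $\cD$ is a division ring.

\subsection{Reduction from 3SAT}

An element of $\cD$ has $L^2$ coordinates. We show that $O(1)$ ring operations can compute on most of them in parallel, up to a small loss in the exponent.

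\begin{lemma}\label{lem:arith}
Given a formula, one can choose $b$ with $n^{1/2}\le L=O(n^{1/2+\delta})$ and construct, in time $2^{O(L)}$, a system of $O(1)$ equations whose constants lie in $\cA$ and have degree at most $k=O(1)$, such that:
\begin{enumerate}
\item if the formula is satisfiable, then there is a solution in $\cA$ with all unknowns of degree at most $k$;
\item if there is a solution in $\cD$, then the formula is satisfiable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\{0,\dots,r-1\}^2$, and for $g=(g',g'')\in\Omega$ let $m_i(g)=X_i^{g'}Z_i^{g''}$. We identify an \emph{array} $x:\Omega^d\to\K$ with the element
\[
\sum_{g_1,\dots,g_d}x(g_1,\dots,g_d)\,m_1(g_1)\cdots m_d(g_d)\in\cD.
\]
The generators $X_0,Z_0$ are kept as work space.

Call an operation on arrays \emph{expressible} if it is described by $O(1)$ polynomial equations of bounded length, with constants of degree $O(1)$ and possibly auxiliary unknowns, in the following sense. In every solution over $\cD$ with valid inputs, the output is correct. If the inputs have entries in $\F_q$, then so does the output, and there is a solution in $\cA$ of degree $O(1)$. A composition of $O(1)$ expressible operations is expressible.

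\medskip\noindent\emph{Projection.}
Conjugating by $X_0$ multiplies $m_0(g)$ by $\omega^{-g''}$, and conjugating by $Z_0$ multiplies it by $\omega^{g'}$. So the arrays are exactly the elements that commute with $X_0$ and $Z_0$. Let $\Pi$ be the $\K$-linear map that deletes all reduced monomials involving $X_0$ or $Z_0$. Then $y=\Pi(v)$ if and only if $y$ is an array and
\[
v-y=(G-X_0GX_0^{-1})+(G'-Z_0G'Z_0^{-1})
\]
for some $G,G'\in\cD$. If $v\in\cA$, we can choose $G,G'\in\cA$ of degree at most that of $v$, by solving for one monomial at a time.

\medskip\noindent\emph{Linear maps along an axis.}
Let $\Theta\in\F_q^{\Omega\times\Omega}$ and $1\le i\le d$. Write an array as $x=\sum_hm_i(h)x_h$, where $x_h$ does not involve $X_i$ or $Z_i$, and put
\[
\Theta^{(i)}x=\sum_{\tilde h,h}\Theta_{\tilde hh}\,m_i(\tilde h)\,x_h.
\]
By orthogonality of characters, the map $v\mapsto\sum_gm_i(g)^{-1}v\,m_i(g)$ deletes the reduced monomials involving $X_i$ or $Z_i$, and multiplies the others by $r^2=1$. Applying it to $m_i(h)^{-1}x$ gives $x_h$. Therefore
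\[
\Theta^{(i)}x=\sum_g\kappa_g\,x\,m_i(g),
\qquad
\kappa_g=\sum_{\tilde h,h}\Theta_{\tilde hh}\,m_i(\tilde h)\,m_i(g)^{-1}m_i(h)^{-1}.
\]
This sum is too long, but the work space compresses it. Set
\[
\kappa=\sum_g\kappa_g\,m_0(g)^{-1},\qquad\kappa'=\sum_gm_i(g)\,m_0(g).
\]
Both have degree $O(1)$. Since $\Pi(m_0(g)^{-1}m_0(\tilde g))$ is $1$ for $g=\tilde g$ and $0$ otherwise, we get $\Theta^{(i)}x=\Pi(\kappa x\kappa')$. So $\Theta^{(i)}$ is expressible.

\medskip\noindent\emph{Pointwise products.}
We use progression-free sets, as in \cite{CopW}. Let $S$ be a largest subset of $\{0,\dots,(r-1)/2\}$ with no nontrivial three-term progression, found by exhaustive search. Behrend \cite{Behrend} proved that $|S|\ge r^{1-o(1)}$. Put $T=S\times S\subseteq\Omega$. For $g,h\in T$ we have
\[
m_i(g)m_i(h)=\omega^{g''h'}m_i(g+h),\qquad g+h\in\Omega.
\]
Moreover $g+h=2\tilde h$ with $\tilde h\in T$ forces $g=h=\tilde h$. Let $\Theta$ send $m_i(2h)$ to $\omega^{-h'h''}m_i(h)$ for $h\in T$, and send the other $m_i(g)$ to zero. If $x$ and $y$ are supported on $T^d$, then $\Theta^{(1)}\cdots\Theta^{(d)}(xy)$ is their pointwise product $x\odot y$. So $\odot$ is expressible on such arrays.

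\medskip\noindent\emph{Permutations.}
Represent a function on $T^{d-1}$ by an array supported on $T^d$ that does not depend on the last coordinate in $T$. For a permutation $\sigma$ of $T^{d-1}$, put $x^\sigma(z)=x(\sigma^{-1}z)$. Let $\Sigma_i$ be the map along axis $i$ given by the all-ones $T\times T$ matrix, extended by zeros.

Suppose first that $\sigma$ changes only coordinate $i$. Define $0/1$ arrays on $T^{d-1}\times T$ by $\alpha(z,j)=[\sigma(z)_i=j]$ and $\alpha'(z,j)=[z_i=j]$. At $(z,j)$, the array $\Sigma_i(\alpha\odot x)$ holds the value that $\sigma$ moves to position $j$ on the axis-$i$ line through $z$. Hence
\[
x^\sigma=\Sigma_d\big(\alpha'\odot\Sigma_i(\alpha\odot x)\big).
\]

Every permutation of $T^{d-1}$ is a product of $2d-3$ permutations of this kind \cite{Benes}. To recall why, write points as $(z_1,\bar z)$. The edges $\bar z\to\overline{\sigma z}$ form a $|T|$-regular bipartite multigraph, which has a proper edge coloring with color set $T$. Move the first coordinate of each point to its color, route $\bar z$ within each color by induction, and then correct the first coordinate. So $x\mapsto x^\sigma$ is expressible for every $\sigma$.

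\medskip\noindent\emph{The formula.}
Take the least $b$ with $|T|^{d-1}\ge3n$. Then $n^{1/2}\le L\le n^{(d+1)/(2d-2)+o(1)}$. Assume that each clause has three literals, possibly repeated, and give every occurrence of a literal its own point of $T^{d-1}$. Let $\sigma$ cycle the occurrences of each variable, and let $\psi$ cycle the three points of each clause. Both fix the unused points. Let $s(z)=1$ if $z$ holds a positive literal, and $s(z)=0$ otherwise.

Start from an unknown array. Restrict its first $d-1$ coordinates to $T$ by maps along those axes, and apply $\Sigma_d$. This yields an arbitrary function $x:T^{d-1}\to\K$. With $y=x+s$, require
\[
x^\sigma=x,\qquad y\odot y^\psi\odot y^{\psi^2}=0.
\]
A satisfying assignment gives a $0/1$ solution, with $x=0$ on unused points. Conversely, in any solution the first equation gives each variable a single value in $\K$. Since $\K$ is a field, the second says that each clause has a point with $x(z)=s(z)$. Setting a variable to true exactly when its value is $1$ then satisfies every clause. We used $O(1)$ expressible operations, so the lemma follows.
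\end{proof}

\subsection{Reduction to matrix equations}

We now evaluate the unknowns in a constant number of matrix representations of $\cA$. A low-degree test will tie the evaluations together.

Fix $\Xi\subseteq\F_q^*$ consisting of $4k+15$ elements with distinct $r$-th powers. This is possible for large $n$, since there are $(q-1)/r=2^b+1$ such powers. The \emph{grid} is $\Xi^{2d+2}$, with one coordinate $p_Y$ for each generator $Y$. A grid point $p$ defines a homomorphism $\rho_p$ from $\cA$ to the matrices acting on $(\F_q^r)^{\otimes(d+1)}=\F_q^L$. The generators $X_i$ and $Z_i$ act on the $i$-th factor, with basis $(e_j)_{j\in\mathbb Z_r}$, by
\[
\rho_p(X_i)e_j=p_{X_i}e_{j+1},\qquad\rho_p(Z_i)e_j=p_{Z_i}\omega^je_j.
\]
Thus $\rho_p(Y^r)$ is the scalar $p_Y^r$. For reduced monomials $\mu,\mu'$, the trace of $\rho_p(\mu)\rho_p(\mu')^{-1}$ is $L=1$ if $\mu=\mu'$, and $0$ otherwise. So the $\rho_p(\mu)$ form a basis of the $L\times L$ matrices.

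A \emph{family} $W=(W_p)$ has one matrix for each grid point. Families are added and multiplied pointwise, and $\rho(P)$ denotes the family $(\rho_p(P))$. Every family has an expansion
\begin{equation}\label{eq:coef}
W_p=\sum_\mu c_\mu(p)\rho_p(\mu),\qquad c_\mu(p)=\tr\big(W_p\,\rho_p(\mu)^{-1}\big).
\end{equation}
A \emph{line in direction $Y$} is a maximal set of grid points that differ only in $p_Y$. We parametrize it by $t=p_Y^r$. A function on the line has \emph{degree at most $h$} if it is a linear combination of $t^{-h},\dots,t^h$. A family has degree at most $h$ \emph{in direction $Y$} if every $c_\mu$ does so on every such line.

\begin{claim}\label{cl:family}
\begin{enumerate}
\item[(a)] Let $2h<|\Xi|$. The map $P\mapsto\rho(P)$ is a bijection from the elements of $\cA$ of degree at most $h$ to the families of degree at most $h$ in all directions.
\item[(b)] Let $\Lambda\in\cA$ have degree $0$. Multiplying a family by $\rho(\Lambda)$, on either side, raises its degree in any direction by at most $1$.
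\item[(c)] For each $Y$ and $p$ there is an explicit basis of $\F_q^L$ with the following property. Written in these bases, the entries of $\rho_p(\mu)^{\pm1}$ have degree at most $1$ on every line in direction $Y$, for every reduced monomial $\mu$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) is interpolation on a product set, applied to each $c_\mu$. Part (b) holds because a product of two reduced monomials is a scalar multiple of a reduced monomial, times a product of distinct central variables.

For (c), let $Y$ be $X_i$ or $Z_i$, and let $Y'$ be the other of the two. We change basis only in the $i$-th factor. Take $v_0=e_0$ if $Y=X_i$, and $v_0=\sum_je_j$ if $Y=Z_i$. Put $v_j=\rho_p(Y)^jv_0$ for $0\le j<r$. Then $\rho_p(Y')v_j=p_{Y'}\omega^{\pm j}v_j$, with the sign determined by $Y$. These eigenvalues are distinct, so the $v_j$ form a basis. In this basis, all generators other than $Y$ are constant along the line. The generator $Y$ sends $v_j$ to $v_{j+1}$ for $j<r-1$, and sends $v_{r-1}$ to $tv_0$. So for $|e|<r$, each entry of $\rho_p(Y)^e$ is one of the functions $0,1,t,t^{-1}$.
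\end{proof}

Part (c) is what lets us test the degree using only matrix products. Given a family $W$ and a direction $Y$, define a family $W^Y$ as follows. On each line in direction $Y$, write the matrices in the bases of (c). Keep those at the first $2k+3$ points, and extend their entries to the whole line as functions of degree at most $k+1$. Then return to the standard basis. We record three properties.
\begin{itemize}
\item Each $W^Y_p$ is a sum of $2k+3$ terms $CW_{p'}C'$ with known matrices $C,C'$.
\item If $W$ has degree at most $k$ in direction $Y$, then $W^Y=W$. This follows from (c) and the first formula in \eqref{eq:coef}.
\item For any $W$, the family $W^Y$ has degree at most $k+2$ in direction $Y$. This follows from (c) and the second formula in \eqref{eq:coef}, since the trace does not depend on the basis.
\end{itemize}

\begin{center}
\begin{boxedminipage}{0.96\linewidth}
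\smallskip
\noindent\textbf{Input}: The system of Lemma~\ref{lem:arith}, with unknowns $w_i$.\\
\textbf{Output}: $c_1=O(1)$ equations in $L\times L$ matrices $W_{i,p}$, each attached to a grid point.

\smallskip
\noindent\textbf{Construction}: For every grid point $p$,
\begin{itemize}
\item copy each equation of the system, replacing $w_i$ by $W_{i,p}$ and $\kappa$ by $\rho_p(\kappa)$;
\item for every $i$ and every generator $Y$, add the equation $W_{i,p}=W^Y_{i,p}$.
\end{itemize}
\end{boxedminipage}
\end{center}

\begin{lemma}[Completeness]\label{lem:mcomp}
If the system has a solution in $\cA$ of degree at most $k$, then the matrix equations have a solution.
\end{lemma}
\begin{proof}
Take $W_i=\rho(w_i)$. The copied equations hold because each $\rho_p$ is a homomorphism. The others hold because $W_i$ has degree at most $k$ in every direction.
\end{proof}

The next lemma is the heart of the proof. A defect of small rank can be annihilated by a single nonzero element of $\cA$, and we can then divide by that element in $\cD$.

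\begin{lemma}[Soundness]\label{lem:msound}
If under some assignment every defect of the matrix equations has rank less than $L/c_1$, then the system has a solution in $\cD$.
\end{lemma}
\begin{proof}
We look for $\Lambda\in\cA$ of degree $0$ such that $\rho_p(\Lambda)E=0$ whenever $E$ is the defect of an equation attached to $p$. Such a $\Lambda$ has $L^2$ coefficients in $\F_q$. A defect $E$ imposes at most $L\cdot\rank E$ homogeneous linear conditions, so there are fewer than $L^2$ conditions in all. Hence a nonzero $\Lambda$ exists. In the same way there is a nonzero $\Lambda'$ of degree $0$ with $E\rho_p(\Lambda')=0$ for all these defects.

Now $\rho(\Lambda)W_i=\rho(\Lambda)W_i^Y$ for every $Y$. By Claim~\ref{cl:family}(b), this family has degree at most $k+3$ in every direction. The same holds for $W_i\rho(\Lambda')$. By Claim~\ref{cl:family}(a), there are $P_i,P_i'\in\cA$ of degree at most $k+3$ with
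\[
\rho(\Lambda)W_i=\rho(P_i),\qquad W_i\,\rho(\Lambda')=\rho(P_i').
\]
Consider the following identities:
\begin{align*}
P_i\Lambda'&=\Lambda P_i'&&\text{for every }i,\\
P_i+P_j&=P_l&&\text{for each equation }w_i+w_j=w_l,\\
P_iP_j'&=P_l\Lambda'&&\text{for each equation }w_iw_j=w_l,\\
P_i&=\Lambda\kappa&&\text{for each equation }w_i=\kappa.
\end{align*}
Each of them holds after applying $\rho$, because $\rho(\Lambda)$ annihilates the defects. For example,
\[
\rho(P_iP_j')=\rho(\Lambda)W_iW_j\rho(\Lambda')=\rho(\Lambda)W_l\rho(\Lambda')=\rho(P_l\Lambda').
\]
Both sides of each identity have degree at most $2k+7$, and $2(2k+7)<|\Xi|$. By Claim~\ref{cl:family}(a), the identities hold in $\cA$.

In the division ring $\cD$, put $w_i=\Lambda^{-1}P_i=P_i'\Lambda'^{-1}$. The equations for sums and constants hold. For a product equation,
\[
w_iw_j=\Lambda^{-1}P_iP_j'\Lambda'^{-1}=\Lambda^{-1}P_l=w_l.\qedhere
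\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Rewrite the matrix equations as a system, and combine Lemmas~\ref{lem:arith}, \ref{lem:mcomp} and~\ref{lem:msound}. The rewriting loses only a constant factor in the ranks. Finally $q=(r+1)^2\le L$.
\end{proof}

\subsection{Reduction to \gr}

The unknown in \gr is linear only over $\F_2$, while Theorem~\ref{thm:matrix} concerns maps that are linear over $\F_q$. The next lemma bridges the two, and is proved in Appendix~\ref{app:linear}. In this subsection, ranks and dimensions are over $\F_2$.

\begin{lemma}\label{lem:linear}
Let $W$ be an $\F_2$-linear map between finite $\F_q$-vector spaces. Suppose that $\rank(W\lambda-\lambda W)\le\ell$ for every $\lambda\in\F_q$. Then $\rank(W-W')\le4\ell$ for some $\F_q$-linear map $W'$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gaprank}]
Apply Theorem~\ref{thm:matrix} with $\delta/2$, and let the unknowns be $W_1,\dots,W_{c'}$. Put $m=L\log q$. A point of $U$ is a pair $(u,u')$ of vectors in $\F_q^L$. A point of $V$ is a pair $(a,a')$ of elements of $(\F_q^L)^{c'}$. Thus $D=2m$ and $M=(2c'+2)m$.

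The constraints are listed below. The last column gives $\dim\pi(\Gamma_F)-e$ when $F$ has the form $(W\oplus W)(u,u')=(Wu,Wu')$, for an $\F_2$-linear map $W=(W_1,\dots,W_{c'})$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llcl}
\hline
constraint & $\pi(u,u',a,a')$ & $e$ & value at $W\oplus W$\\
\hline
once & $(u,\ a)$ & $m$ & $0$\\
for each $\lambda\in\F_q$ & $(u'-\lambda u,\ a'-\lambda a)$ & $m$ & $\rank(W\lambda-\lambda W)$\\
for $W_i+W_j=W_l$ & $a_i+a_j-a_l$ & $0$ & $\rank(W_i+W_j-W_l)$\\
for $W_iW_j=W_l$ & $(u'-a_j,\ a_i'-a_l)$ & $m$ & $\rank(W_iW_j-W_l)$\\
for $W_i=\kappa$ & $a_i-\kappa u$ & $0$ & $\rank(W_i-\kappa)$\\
\hline
\end{tabular}
\end{center}
To check the fourth row, substitute $u''=u'-W_ju$. The image becomes $(u'',\,W_iu''+(W_iW_j-W_l)u)$. The second row is similar, and the others are immediate. There are at most $q+c+1\le D$ constraints. A solution $W$ of the system gives $\exc(W\oplus W)=0$, which proves completeness.

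For soundness, suppose that $\exc(F)\le\ell$, and write $F$ as
\[
a=F_{11}u+F_{12}u',\qquad a'=F_{21}u+F_{22}u'.
\]
The first constraint, and those for $\lambda=0$ and $\lambda=1$, say respectively that
\[
F_{12},\qquad F_{21},\qquad F_{21}+F_{22}-F_{11}-F_{12}
\]
have rank at most $\ell$. So $\rank(F_{22}-F_{11})\le3\ell$. With $W=F_{11}$, this gives $\rank(F-W\oplus W)\le5\ell$.

Changing $F$ by a map of rank $t$ changes its excess by at most $t$. Hence $\exc(W\oplus W)\le6\ell$. By the second row and Lemma~\ref{lem:linear}, some $\F_q$-linear $W'$ has $\rank(W-W')\le24\ell$. Then $\exc(W'\oplus W')\le54\ell$. So under $W'$, every defect has rank at most $54\ell/\log q$ over $\F_q$. Take $\gamma=\gamma'/108$ and $\ell=\gamma D$. This bound becomes $\gamma'L$, and so the formula is satisfiable.
\end{proof}

\section{Normalized QP-Ratio}\label{sec:nqpr}

The GainRatio of a graph with nonnegative edge weights $W$ is the \nqpr value of $-W$. It looks more special than \qpr, since all entries have one sign. A double cover removes the signs and makes the degrees equal at the same time.

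\begin{theorem}
Theorem~\ref{thm:main} also holds for GainRatio, on graphs that have edge weights in $\{0,1,2\}$ and equal weighted degrees. In particular it holds for \nqpr.
\end{theorem}
\begin{proof}
Let $A\ne0$ be the matrix from Theorem~\ref{thm:main}. (If $A=0$, the formula is already known to be unsatisfiable.) Take the vertex set $[N]\times\{\pm1\}$, and join distinct vertices $(i,s)$ and $(j,t)$ by an edge of weight $1-st\,a_{ij}$. Every degree is $2N-1$. For $z\in\{-1,0,1\}^{2N}$, put $y_i=(z_{i,1}-z_{i,-1})/2$. Then $\norm y_\infty\le1$ and $\norm y_1\le\norm z_1/2$, so
\[
-z^TWz=-\Big(\sum_{i,s}z_{i,s}\Big)^2+\norm z_1+4y^TAy\le\big(1+2\,\opt(A)\big)\norm z_1.
\]
Equality holds for $z_{i,s}=sx_i$, where $x$ is optimal for $A$. So the GainRatio is exactly
\[
\frac{1+2\,\opt(A)}{2N-1}.
\]
A nonzero entry of $A$ gives a two-variable solution of value $1$. Hence $1+2\,\opt(A)$ lies between $2\,\opt(A)$ and $3\,\opt(A)$, and the gap shrinks by a factor of at most $3/2$.
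\end{proof}

\appendix

\section{Maps that are almost linear over $\F_q$}\label{app:linear}

Kazhdan and Polishchuk \cite{KP} prove statements like Lemma~\ref{lem:linear} for general group actions. We need a bound that is linear in $\ell$. It comes from the following version, over $\F_2$, of an argument of Flanders \cite{Flanders}.

\begin{lemma}\label{lem:compress}
Let $\cT$ be a linear space of maps $E\to E'$ between finite $\F_2$-vector spaces. Then there are an integer $R\le2\E_{T\in\cT}\rank T$, a subspace $E_0\subseteq E$ of codimension $R$, and a subspace $E_0'\subseteq E'$ of dimension $R$, such that $TE_0\subseteq E_0'$ for all $T\in\cT$.
\end{lemma}
\begin{proof}
We use induction on $\dim E$. If $\cT=\{0\}$, take $R=0$. Otherwise fix $T_1\in\cT$ of rank $R_1>0$, and choose bases in which $T_1=\left(\begin{smallmatrix}I&0\\0&0\end{smallmatrix}\right)$. The lower right block $\bar T$ of $T\in\cT$ is the induced map $\ker T_1\to E'/\mathrm{im}\,T_1$. Apply the induction hypothesis to the space of these blocks, obtaining $\bar R\le2\E\rank\bar T$. Pulling the two subspaces back gives the required containment, with $R=R_1+\bar R$.

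To bound $R$, fix $T$ and a largest invertible submatrix of $\bar T$. Let $B$ be the Schur complement of this submatrix on the first $R_1$ rows and columns of $T$. For $T+T_1$ the corresponding complement is $B+I$. Hence
\[
\rank T+\rank(T+T_1)\ge2\rank\bar T+\rank B+\rank(B+I)\ge2\rank\bar T+R_1.
\]
Averaging over $T$ gives $2\E\rank T\ge\bar R+R_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
The maps $W\lambda-\lambda W$ form a linear space over $\F_2$. Take $E_0$ and $E_0'$ from Lemma~\ref{lem:compress}, with $R\le2\ell$. Let $G$ be the $\F_q$-span of $\{(u,Wu):u\in E_0\}$. For $u\in E_0$ we have $\lambda Wu\in W\lambda u+E_0'$. So every $(u,a)\in G$ satisfies $a-Wu\in E_0'$.

The projection of $G$ to the first coordinate is an $\F_q$-subspace containing $E_0$. Choose an $\F_q$-linear $W'$ whose graph over this subspace lies in $G$. Then $(W-W')E_0\subseteq E_0'$, and so $\rank(W-W')\le2R\le4\ell$.
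\end{proof}

\section{Reduction to an unweighted instance}\label{app:unweighted}

\begin{proof}[Proof of Lemma~\ref{lem:blowup}]
We replace each entry of $Q$ by a pseudorandom block of proportional density. For $s\in\F_P$, let $G_s$ be the symmetric $0/1$ matrix indexed by $\F_P^2$ that has a $1$ at $((x,y),(x',y'))$ exactly when $xx'+y+y'=s$. These matrices have disjoint supports and row sums $P$. Let $\mathbf 1$ be the all-ones matrix of order $P^2$.

Two distinct rows of $G_s$ share exactly one $1$ if their $x$-coordinates differ, and none otherwise. So $G_s^2$ equals $PI+\mathbf 1$ minus a positive semidefinite block diagonal matrix. It follows that $G_s-\mathbf 1/P$ has operator norm at most $\sqrt P$.

Choose sets $S_{ij}=S_{ji}\subseteq\F_P$ of size $|Q_{ij}|$. Let $A$ be the block matrix with blocks $\sign(Q_{ij})\sum_{s\in S_{ij}}G_s$, with its diagonal then set to zero. Its entries lie in $\{-1,0,1\}$, and $A-Q\otimes\mathbf 1/P$ has operator norm at most $1+\sqrt P\,\norm Q_1$. Since $\norm x_2^2\le\norm x_1$ when $\norm x_\infty\le1$, the values $\val(A)$ and $\val(Q\otimes\mathbf 1/P)$ differ by at most this amount.

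Finally, let $z$ be the vector of block averages of $x$. Then
\[
x^T(Q\otimes\mathbf 1/P)x=P^3z^TQz,\qquad\norm x_1\ge P^2\norm z_1,
\]
with equality when $x$ is constant on blocks. As $\val(Q)\ge0$, this gives $\val(Q\otimes\mathbf 1/P)=P\,\val(Q)$. The lemma follows because $\val(A)=\opt(A)$.
\end{proof}

\end{document}
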